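# Constant-cost communication for stable matrices: the threshold is sign-rank four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harms and Zamaraev proved that matrices of sign-rank 3, and unit disk graphs, have constant randomized communication cost exactly when they are *stable*, that is, free of large Greater-Than submatrices. We prove this for all matrices of sign-rank 4 and show that it fails for sign-rank 5. We also prove their conjecture that a stable class excluding a tree and the bipartite complement of a tree has constant cost. The proof yields a combinatorial characterization of constant-cost Equality protocols. Finally, we show that every stable small graph class has an implicit representation.

## 1. Introduction

Matrices $M:A\times B\to\{0,1\}$ are finite and nonempty, and are identified with bipartite graphs. We write $\overline M=1-M$ and view a row $a$ as the function $a(b)=M(a,b)$. The *sign-rank* of $M$ is the least rank of a real matrix that is positive on the 1-entries and negative on the 0-entries.

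Let $\mathsf R(M)$ be the public-coin communication cost with error $1/3$. Let $\mathsf D^{\rm EQ}(M)$ be the deterministic cost with an Equality oracle. Bounded $\mathsf D^{\rm EQ}$ implies bounded $\mathsf R$. For graph classes it also gives an *implicit representation*, meaning adjacency labels of $O(\log n)$ bits [HZ, §2].

A *ladder of length $k$* consists of rows $a_1,\dots,a_k$ and columns $b_1,\dots,b_k$, with repetitions allowed, such that
$$M(a_i,b_j)=1\quad(i<j),\qquad M(a_i,b_j)=0\quad(i>j).$$
Let $\lambda(M)\ge1$ be the maximum length of a ladder. Reversing the order shows that $\lambda(\overline M)=\lambda(M)$. A class is *stable* if $\lambda$ is bounded on it.

A Greater-Than matrix of order $k$ is a ladder of length $k$. Conversely, the odd rows and even columns of a ladder of length $2k$ form a Greater-Than matrix of order $k$. So this is the usual notion of stability, and it is necessary for $\mathsf R=O(1)$ [HZ, §2.3].

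### Previous results

Harms and Zamaraev [HZ, Theorems 1.2 and 1.4] proved $\mathsf D^{\rm EQ}=O(1)$ for stable classes of the following kinds:

- matrices of sign-rank at most 3;
- unit disk graphs, which are a special case of sign-rank 4;
- bipartite graphs that exclude a subdivided star and its bipartite complement, or all long cycles and their bipartite complements.

For general sign-rank 4, the conclusion was known under the much stronger assumption that there is no large all-one submatrix [CH; HZ, §5]. For sign-rank 5, [HZ] showed that Equality protocols can fail, and left $\mathsf R$ open. Göös, Harms, Richter and Sofronova [GHRS] have since proved $\mathsf R=\Theta(\log\log N)$ for the $N\times N$ integer point–line incidence matrices. These are stable and have sign-rank at most 6. To my knowledge, sign-ranks 4 and 5 remained open.

It is conjectured in [HZ, §1.2] that excluding a half-graph, any tree, and the bipartite complement of any tree forces $\mathsf R=O(1)$. The cases I know of are those in [HWZ, HZ].

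Beke, Goh, Hatami, Jaffe and Naylor [BGHJN] recently showed that bounded $\mathsf D^{\rm EQ}$ is equivalent to bounded $\gamma_2$-norm; see also [Car]. That equivalence does not say which of the classes above have bounded norm, and we do not use it.

### New results

The first two theorems determine exactly how far the main theorem of [HZ] extends.

**Theorem 1.** If $M$ has sign-rank at most 4 and $\lambda(M)\le k$, where $k\ge2$, then
$$\mathsf D^{\rm EQ}(M)\le 2^{O(k\log k)},\qquad \mathsf R(M)=O(k^2\log k).$$
Hence, for classes of sign-rank at most 4, stability, $\mathsf R=O(1)$ and $\mathsf D^{\rm EQ}=O(1)$ are equivalent.

**Theorem 2.** For infinitely many $N$ there is a matrix with at most $N$ rows and at most $N$ columns that has sign-rank at most 5, no $2\times2$ all-one submatrix, and $\mathsf R=\Omega(\log\log N)$. In particular, these matrices form a stable class.

The next theorem contains [HZ, Theorem 1.4] and proves the conjecture on trees.

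**Theorem 3.** Let $\mathcal M$ be a stable class. Suppose that each of $\mathcal M$ and $\{\overline M:M\in\mathcal M\}$ excludes, as induced subgraphs, either some fixed forest or all sufficiently long cycles. Then $\mathsf D^{\rm EQ}(\mathcal M)=O(1)$.

Let $\pi$ be a probability distribution on the 1-entries of $M$. The *$\pi$-walk* $v_0,v_1,v_2,\dots$ starts with $(v_0,v_1)\sim\pi$. Each later vertex is drawn from $\pi$ conditioned on the current vertex. Thus the walk alternates between rows and columns, and every edge it traverses has law $\pi$. For odd $j$, put
$$p_j(\pi)=\Pr[M(v_0,v_j)=1],\qquad \kappa(M)=\inf_\pi p_3(\pi).$$
Set $\kappa(M)=1$ if $M$ has no 1-entries.

**Theorem 4.** A class $\mathcal M$ has $\mathsf D^{\rm EQ}(\mathcal M)=O(1)$ if and only if it is stable and $\kappa(M),\kappa(\overline M)$ are bounded away from zero for $M\in\mathcal M$.

A graph class has *linear neighbourhood complexity* if, for some $C$, the neighbourhoods in each of its graphs have at most $C|S|$ traces on every nonempty vertex set $S$. A hereditary class is *small* if, for some $C$, it has at most $n!\,C^n$ labelled $n$-vertex graphs.

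Sylvester, Zamaraev and Zhukovskii [SZZ] proved that small classes have linear neighbourhood complexity, which gives labels of $O(\log^2n)$ bits. The Small Implicit Graph Conjecture asks for $O(\log n)$ bits. It is known for small classes that exclude a biclique as a subgraph [BDSZ]. We extend this to all stable small classes.

**Theorem 5.** Every stable graph class of linear neighbourhood complexity has $\mathsf D^{\rm EQ}=O(1)$. Hence every stable small class has an implicit representation.

*Diagonals.* In [HZ], the sign-rank of a graph ignores the diagonal of its adjacency matrix. This makes no difference here. One Equality query detects diagonal inputs, and stability does not depend on the diagonal. To see the latter, take a Greater-Than submatrix of order $2m$. For each $i\le m$, choose a row and a column with indices in $\{2i-1,2i\}$ that are different vertices. Each chosen pair shares a vertex with at most two others, so at least $m/3$ of them form a ladder that avoids the diagonal.

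## 2. From covers to protocols

A rectangle $A'\times B'$ in a matrix is *dominated* if some column of the matrix is 1 throughout $A'$, or some row is 1 throughout $B'$. The rectangle itself may contain zeros.

An *$(s,t)$-cover* is a family of dominated rectangles that covers all 1-entries, with each row in at most $s$ rectangles and each column in at most $t$. A *$t$-cover* is a $(t,t)$-cover.

The next lemma abstracts the induction on ladder length used in [GPT, OPS, HZ].

**Lemma 6.** Let $\lambda(M)\le k$. If every submatrix of $M$ and of $\overline M$ has a $t$-cover, then $\mathsf D^{\rm EQ}(M)\le k(t^2+2)$. If they all have $(1,t)$-covers, then $\mathsf R(M)=O(k\log(2kt))$.

*Proof.* Let $A'\times B'$ be a submatrix of a matrix $K$. Suppose that a column $b$ of $K$ is constantly $\alpha$ on $A'$, that a row $a$ of $K$ is constantly $\beta$ on $B'$, and that $\alpha\ne\beta$. Then
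$$\lambda(K[A',B'])<\lambda(K).\tag{1}$$
Indeed, any ladder in $A'\times B'$ can be extended by $(a,b)$: append the pair if $\alpha=1$, and prepend it if $\alpha=0$.

The protocol runs in rounds. At the start of a round, both players know a submatrix $K$ containing their input $(x,y)$. Let $a_0,b_0$ be its first row and column. They announce $\alpha=K(x,b_0)$ and $\beta=K(a_0,y)$, and pass to the submatrix $K'$ consistent with these values.

- If $\alpha\ne\beta$, they continue in $K'$. By (1), $\lambda$ has decreased.
- If $\alpha=\beta=0$, they use a fixed $t$-cover of $K'$. With at most $t^2$ Equality queries, they look for a rectangle containing $(x,y)$. If there is none, the answer is 0. Otherwise both know such a rectangle, and they continue in it. Inequality (1) applies, using either its dominating column with $a_0$, or its dominating row with $b_0$.
- If $\alpha=\beta=1$, they do the same with $\overline{K'}$, answering 1 if there is no common rectangle.

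There are at most $k$ rounds, which proves the first bound.

With $(1,t)$-covers, Alice has at most one rectangle. She sends a random hash of its name with $\lceil\log_2(3kt)\rceil$ bits, and Bob reports whether one of his rectangles matches. A false match has probability at most $1/(3k)$ per round. Stopping after $k$ rounds gives the second bound. ∎

## 3. Sign-rank 4 and linear neighbourhood complexity

Let $c\ge1$ be an integer. A column $b$ is *$c$-removable* if there is a set $H$ of at most $c$ other columns with the following property: every row that has a 1 at $b$ and a 1 elsewhere has a 1 in $H$.

**Lemma 7.** Suppose that $\lambda(M)\le k$ and every submatrix of $M$ has a $c$-removable column. Then $M$ has a $(1,Q^k)$-cover, where $Q=c(k+1)$.

*Proof.* Repeatedly delete a removable column, and order the columns so that those deleted earlier are larger. For a nonzero row $a$, let $f(a)$ be the smallest column in which it has a 1. Each column $b$ then has a set $H(b)$ of at most $c$ smaller columns such that
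$$a(b)=1\ \text{ and }\ f(a)\ne b\quad\Longrightarrow\quad a\text{ has a 1 in }H(b).\tag{2}$$

For each column $v$, let $A_v=f^{-1}(v)$. Let $B_v$ consist of the columns that have a 1 in some row of $A_v$. The rectangle $A_v\times B_v$ is dominated by $v$. These rectangles cover the 1-entries, and each row lies in at most one of them.

*Claim.* Let $X$ be a set of rows with distinct $f$-values, all having a 1 in column $v$. Let $\theta<|X|$ be a positive integer. Then there is a column $v'<v$ with at least $\theta/c$ ones in $X$, such that every column $u\le v'$ has at most $\theta$ ones in $X$.

To prove the claim, let $w\le v$ be the smallest column with more than $\theta$ ones in $X$. At most one row of $X$ has $f$-value $w$. By (2), at least $\theta$ rows of $X$ have a 1 in $H(w)$. Take for $v'$ the column of $H(w)$ with the most ones in $X$. Since $v'<w$, it has both required properties.

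Now suppose that a column $v_0$ lies in at least $Q^k$ rectangles. Choose a set $X_0$ of $Q^k$ rows with distinct $f$-values and a 1 at $v_0$. For $i=0,\dots,k-1$, apply the claim to $X_i$ and $v_i$ with
$$\theta=cQ^{k-i-1}=|X_i|/(k+1).$$
This gives a column $v_{i+1}<v_i$. Choose $X_{i+1}\subseteq X_i$ consisting of exactly $Q^{k-i-1}$ rows with a 1 at $v_{i+1}$.

Each of $v_{i+1},\dots,v_k$ has at most $|X_i|/(k+1)$ ones in $X_i$. So for each $0\le i\le k$, some row $a_i\in X_i$ is zero on all these columns. Then $a_i(v_j)=1$ exactly when $j\le i$. In reverse order, this is a ladder of length $k+1$, a contradiction. ∎

**Proof of Theorem 1.** Choose $u_a,v_b\in\mathbb R^4$ with all $\langle u_a,v_b\rangle\ne0$, such that $M(a,b)=1$ exactly when $\langle u_a,v_b\rangle>0$. After a small perturbation, the $v_b$ are in general linear position and have nonzero last coordinates.

Bob announces the sign of his last coordinate, and the players restrict to the columns with that sign. After positive rescaling, these columns are points $p_b\in\mathbb R^3$ in general position. Each row has the form $a(b)=\mathbf 1[g_a(p_b)>0]$, where $g_a$ is an affine function that vanishes at none of the points.

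Matrices of this form are closed under complementation and taking submatrices. By Lemmas 6 and 7, it suffices to show that each has a 5-removable column. We use the geometric facts that [HZ, Appendix A] applies to sparse incidence graphs.

If there are at most six points, any column is 5-removable. If some point $p$ lies in the convex hull of the others, Carathéodory's theorem places it in the convex hull of at most four of them. An affine function that is positive at $p$ is positive at one of those four, so $p$ is removable.

Otherwise the points are the vertices of a 3-polytope. Its graph is planar, so some vertex $p$ has at most five neighbours. Let $H$ be this set of neighbours. Suppose an affine function $g$ is positive at $p$ and at another vertex $q$, but is nonpositive on $H$. Then $p$ is a strict local maximum of $g$, and hence its unique maximum on the polytope. There is therefore an edge path from $q$ to $p$ along which $g$ increases. Its penultimate vertex lies in $H$ and has positive value, a contradiction. Thus $p$ is 5-removable. ∎

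**Proof of Theorem 5.** We use Haussler's packing lemma [Hau] in its shatter-function form. Suppose a set system on $m$ points has at most $Cs$ traces on every set of $s\ge1$ points. Then, for $1\le\delta\le m$, any subfamily whose pairwise symmetric differences have size at least $\delta$ has at most $C'm/\delta$ members. Here $C'$ depends only on $C$.

Take a submatrix with $n\ge2$ columns of an adjacency matrix in the class, or of its complement. Delete duplicate rows, which does not affect removability. At most $Cn$ rows remain. By symmetry of adjacency, the columns have at most $Cs$ traces on any $s$ rows. The packing lemma therefore gives two columns $b,b'$ that differ in at most $CC'$ rows. (This consequence is standard; see [SZZ].)

Put $b'$ in $H$. For each row that has a 1 at $b$, a 0 at $b'$, and another 1, add the column of one such other 1 to $H$. This shows that $b$ is $\lceil CC'+1\rceil$-removable. A lone column is trivially removable. Lemmas 6 and 7 now give the first assertion, and [SZZ, Theorem 1] gives the second. ∎

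## 4. Sign-rank 5

We use point–box incidences, the candidate proposed in [HZ]. We apply a random-prefix argument of the kind used for Greater-Than [Vio]. The argument survives a random thinning of the points that removes all 4-cycles.

**Proof of Theorem 2.** Fix $n\ge2$, and put
$$q=8n^4,\qquad N=n^2q^n,\qquad \Sigma=\{0,\dots,q-1\}.$$
A *point* is a pair $p=(x,y)\in\Sigma^n\times\Sigma^n$. For $1\le i\le n$, a *box of level $i$* is obtained by fixing the first $i$ symbols of $x$ and the first $n-i$ symbols of $y$. There are $nq^n\le N$ boxes. Let $B_i(p)$ be the unique box of level $i$ containing $p$.

*Sign-rank.* Read $x$ and $y$ as integers in base $q$. Each box is then a product of integer intervals $[\alpha,\beta]\times[\gamma,\delta]$. As in [PT], consider
$$\tfrac92-5^{\alpha-x}-5^{x-\beta}-5^{\gamma-y}-5^{y-\delta}.$$
This is positive if the point lies in the box and negative otherwise. It is a sum of five rank-one terms, so the incidence matrix has sign-rank at most 5.

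*An orthogonality estimate.* Fix an involution $\tau$ of $\Sigma$ with no fixed points. Obtain $B_i'(p)$ from $B_i(p)$ by replacing the prescribed symbol $x_i$ with $\tau(x_i)$. Then $p\notin B_i'(p)$. For a set $S$ of boxes, define
$$D_i(p)=\mathbf 1[B_i(p)\in S]-\mathbf 1[B'_i(p)\in S],\qquad F_S(p)=\frac1n\sum_{i=1}^nD_i(p).$$
Applying $\tau$ to $x_i$ negates $D_i$ and leaves $D_j$ unchanged for $j<i$. Hence the $D_i$ are pairwise orthogonal under the uniform distribution on points. It follows that $\mathbb E F_S^2\le1/n$, and so $\mathbb E|F_S|\le n^{-1/2}$.

*Thinning.* Sample $p_1,\dots,p_N$ independently and uniformly. Since $|F_S|\le1$, Hoeffding's inequality and a union bound show that
$$\sum_{j=1}^N|F_S(p_j)|\le \frac{2N}{\sqrt n}\quad\text{for every }S,\tag{3}$$
except with probability at most $2^{nq^n}e^{-2N/n}<1/2$.

Call $j$ *bad* if some $p_{j'}$ with $j'\ne j$ lies in two of the boxes containing $p_j$. Two boxes of different levels intersect in at most a $q^{-n-1}$ fraction of all points. Thus
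$$\Pr[j\text{ is bad}]\le\binom n2Nq^{-n-1}\le\frac1{16}.$$
By Markov's inequality, the probability that more than half of the indices are bad is at most $1/8$.

Fix a sample that satisfies (3) and has at most $N/2$ bad indices. Let $P$ be the set of points with the remaining indices. They are distinct, so $|P|\ge N/2$. The incidence matrix $M$ between $P$ and all boxes has no $2\times2$ all-one submatrix.

*Discrepancy.* Choose $p\in P$ and $i\in\{1,\dots,n\}$ uniformly. Give Alice $p$. Give Bob $B_i(p)$ or $B_i'(p)$, each with probability $1/2$. In any rectangle $U\times S$, the masses of the 1-entries and the 0-entries differ by
$$\frac1{2|P|}\Big|\sum_{p\in U}F_S(p)\Big|\le\frac2{\sqrt n}.$$
The discrepancy bound $\mathsf R\ge\log_2(1/\mathrm{disc})-O(1)$ [KN] gives
$$\mathsf R(M)\ge\tfrac12\log_2n-O(1).$$
Since $\log N=O(n\log n)$, this is $\Omega(\log\log N)$. ∎

## 5. Covers or walks without shortcuts

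Theorems 3 and 4 rest on the following dichotomy.

**Theorem 8.** For every $k$ and $\eta>0$ there is $t$ such that every matrix $M$ with $\lambda(M)\le k$ has at least one of the following:

1. a $t$-cover;
2. a distribution $\pi$ on its 1-entries with $p_j(\pi)\le\eta$ for every odd $j\ge3$.

### 5.1. Tools

The *Littlestone dimension* $\dim X$ of a set of rows is defined recursively. The empty set has dimension $-1$, and a nonempty set has dimension at least 0. For $r\ge0$, we have $\dim X\ge r+1$ exactly when some column splits $X$ into two parts that both have dimension at least $r$. This dimension is monotone under inclusion and is at least the VC dimension.

Besides the minimax theorem, we use two standard results.

- **Shelah–Hodges** [Hod]. If $\lambda(M)\le k$, then the rows of $M$ have Littlestone dimension at most some $d=d(k)$.
- **The $\varepsilon$-net theorem** [HW]. For a finite set system of VC dimension at most $d$ and a probability measure on its points, some set of at most $g(d,\delta)$ points meets every set of measure at least $\delta$.

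For any function $x:B\to\{0,1\}$ and any $Y\subseteq B$, write
$$[x;Y]=\{a\in A:\ a|_Y=x|_Y\}.$$

A *list system of size $\ell$* assigns a set $L(v)$ of at most $\ell$ columns to every row and column $v$. We require that each row $a$ is 1 throughout $L(a)$, and that $b\in L(b)$ for each column $b$.

A 1-entry $(a,b)$ is *settled* if $L(a)\cap L(b)\neq\emptyset$. Its *rank* is $\dim[a;L(b)]$, which is at least 0. Enlarging lists keeps settled entries settled and does not increase ranks.

### 5.2. Lowering the rank

**Lemma 9.** Suppose that $\dim A\le d$ and that outcome 2 of Theorem 8 fails. Let $L$ be a list system of size $\ell$ in which every unsettled 1-entry has rank at most $r$, where $r\ge0$. Then there is a list system $L'$ in which every unsettled 1-entry has rank at most $r-1$, and whose size is bounded in terms of $\ell,d,\eta$.

*Proof.* We build $L'$ by enlarging $L$. Throughout, $L$ denotes the original lists. Call a 1-entry *resolved* if, under $L'$, it is settled or has rank less than $r$. It suffices to resolve all 1-entries whose original rank is exactly $r$.

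Call $x:B\to\{0,1\}$ *generic over $Y$* if
$$\dim[x;Y\cup Z]=r\quad\text{for all }Z\subseteq B\text{ with }|Z|\le1.$$
Call it *strongly generic over $Y$* if the same holds for all $|Z|\le\ell+1$. These are finite analogues of stationary types in stability theory, close to the irreducible classes of [GGKM].

No column splits a set of dimension $r$ into two parts of dimension $r$. This has two consequences.

- **(G1)** Two functions that are generic over $Y$ and agree on $Y$ are equal. So at most $2^{|Y|}$ functions are generic over $Y$.
- **(G2)** If $x$ is generic over $Y$, $a\in[x;Y]$, and $a(c)\ne x(c)$, then $\dim[a;Y\cup\{c\}]<r$.

**Step 1: reduction to strongly generic classes.** Fix a column $b$. Consider each of the at most $2^\ell$ classes $X=[a;L(b)]$ with $a(b)=1$ and $\dim X=r$.

Suppose some $Z$ with $|Z|\le\ell+1$ satisfies $\dim[a';L(b)\cup Z]<r$ for all $a'\in X$. Add one such $Z$ to $L'(b)$. This resolves all of $X\times\{b\}$.

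Suppose there is no such $Z$. Then, for each column $c$, exactly one of the two parts into which $c$ splits $X$ has dimension $r$. Let $x(c)$ be the value of that part in column $c$. Clearly $X=[x;L(b)]$ and $x(b)=1$.

For each $Z$ with $|Z|\le\ell+1$, some $a'\in X$ has $\dim[a';L(b)\cup Z]=r$. By monotonicity, $a'$ agrees with $x$ on $Z$. So $x$ is strongly generic over $L(b)$. In this case call $(b,x)$ a *node*.

For each function $x$ that occurs in a node, fix one column $c_x$ with $x(c_x)=1$. This choice depends only on $x$. For every node $(b,x)$, add $c_x$ to $L'(b)$.

**Step 2: a zero-sum game.** Partition the nodes into at most $2^\ell$ nonempty groups, so that each column occurs at most once in each group. We treat the groups separately. Write one group as $\{(b,x_b):b\in B_0\}$. We must resolve the 1-entries in
$$P=\{(a,b):b\in B_0,\ a\in[x_b;L(b)]\}.$$
For $(a,b)\in P$, put
$$\Delta(a,b)=\{c:a(c)\ne x_b(c)\},\qquad W(a,b)=\Delta(a,b)\cup L(a).$$

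A *strategy* consists of a probability distribution $u_a$ on $\{0,1\}^B$ for each row $a$, and a probability distribution $w_b$ on $B$ for each $b\in B_0$. Its payoff at $(a,b)\in P$ is
$$\Phi(a,b)=u_a(x_b)+w_b(W(a,b)).$$
Set $\varepsilon=\eta/(\ell+2^\ell)$. The strategies form a polytope, and the payoff is linear in the strategy. By the minimax theorem, one of the following holds.

- **(A)** Some strategy has $\Phi\ge\varepsilon$ throughout $P$.
- **(B)** Some distribution $\pi$ on $P$ has $\mathbb E_\pi\Phi\le\varepsilon$ for every strategy.

**Step 3: (B) is impossible.** Assume (B), run the $\pi$-walk, and fix an odd $j\ge3$. Put $x=x_{v_1}$ and $Y=L(v_j)$.

Enumerate $Y$ as $z_1,\dots,z_\ell$, allowing repetitions, in a way that depends only on $v_j$. Given $v_1$, each $z_s$ is independent of $v_0$. Apply (B) with $w_b$ equal to the conditional law of $z_s$ given $v_1=b$. Both terms of the payoff are nonnegative, so
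$$\Pr[z_s\in W(v_0,v_1)]\le\varepsilon.$$

By (G1), we can similarly enumerate the functions generic over $Y$ as $y_1,\dots,y_{2^\ell}$. There is at least one, namely $x_{v_j}$. Given $v_2$, each $y_s$ is independent of $v_1$, and $(v_2,v_1)$ has law $\pi$. Apply (B) with $u_a$ equal to the conditional law of $y_s$ given $v_2=a$. This gives
$$\Pr[y_s=x]\le\varepsilon.$$

By a union bound, with probability at least $1-\eta$ all three of the following hold:
$$L(v_0)\cap Y=\emptyset,\qquad v_0|_Y=x|_Y,\qquad x\text{ is not generic over }Y.\tag{4}$$

We claim that (4) forces $M(v_0,v_j)=0$. Otherwise $(v_0,v_j)$ is a 1-entry that is unsettled under $L$, so
$$\dim[x;Y]=\dim[v_0;L(v_j)]\le r.$$
But $x$ is strongly generic over $L(v_1)$. Hence, for every $Z$ with $|Z|\le1$,
$$\dim[x;Y\cup Z]\ge\dim[x;L(v_1)\cup Y\cup Z]=r.$$
These two bounds show that $x$ is generic over $Y$, contradicting (4).

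Thus $p_j(\pi)\le\eta$ for every odd $j\ge3$. This is outcome 2 of Theorem 8, which we assumed fails.

**Step 4: rounding (A).** Take a strategy as in (A), and enlarge the lists as follows.

- Add to $L'(a)$ each column $c_x$ with $u_a(x)\ge\varepsilon/3$ and $a(c_x)=1$.
- Add to $L'(b)$ each column $c$ with $w_b(c)\ge\varepsilon/(3\ell)$.
- Add to $L'(b)$ at most $g(d,\varepsilon/3)$ columns that meet every set $\Delta(a,b)$ of $w_b$-measure at least $\varepsilon/3$.

The last addition is possible by the $\varepsilon$-net theorem. For fixed $b$, the sets $\Delta(a,b)$ arise from rows by symmetric difference with one fixed set, so they have VC dimension at most $d$.

Let $(a,b)\in P$. Since $\Phi(a,b)\ge\varepsilon$, one of three cases occurs.

1. $u_a(x_b)\ge\varepsilon/3$. By Step 1, $c_{x_b}\in L'(b)$. If $a(c_{x_b})=1$, the entry is settled. Otherwise its rank drops by (G2).
2. $w_b(L(a))\ge\varepsilon/3$. Some column of $L(a)$ was added to $L'(b)$, so the entry is settled.
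3. $w_b(\Delta(a,b))\ge\varepsilon/3$. Then $L'(b)$ meets $\Delta(a,b)$, so the rank drops by (G2).

Every entry of $P$ is therefore resolved. After all groups have been treated, each list has size at most
$$\ell+2^\ell\big(\ell+2+3\ell/\varepsilon+g(d,\varepsilon/3)\big).\qquad∎$$

**Proof of Theorem 8.** Suppose outcome 2 fails. Start with $L(a)=\emptyset$ and $L(b)=\{b\}$. All ranks are at most $d=d(k)$. Apply Lemma 9 for $r=d,d-1,\dots,0$. Since ranks are nonnegative, every 1-entry is now settled. The lists have size at most some $t=t(k,\eta)$.

For each column $c$, take the rectangle
$$\{a:c\in L(a)\}\times\{b:c\in L(b)\}.$$
It is dominated by $c$, and these rectangles form a $t$-cover. ∎

## 6. Proofs of Theorems 3 and 4

**Proof of Theorem 3.** The hypotheses pass to submatrices. By Lemma 6, it suffices to find $t$-covers, with $t$ constant, in each of the two kinds of stable class.

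*An excluded forest $F$.* Fix any division of $F$ into row vertices and column vertices that makes it bipartite. By adding new vertices, extend $F$ to a tree $T$ that contains it as an induced subgraph, respects this division, and has a new leaf attached to each vertex of $F$. Apply Theorem 8 with $\eta=|V(T)|^{-2}$. We show that outcome 2 is impossible.

Given such a distribution $\pi$, map one edge of $T$ to an entry drawn from $\pi$. Extend the map outwards, drawing the image of each new vertex from $\pi$ conditioned on the image of its parent. A map $\varphi$ in the support has probability
$$\prod_{uv\in E(T)}\pi(\varphi(u),\varphi(v))\Big/\prod_{v\in V(T)}\pi(\varphi(v))^{\deg v-1},$$
where $\pi$ also denotes its marginals. This does not depend on the starting edge. Hence every path of $T$ that starts at a row vertex is mapped to a $\pi$-walk.

Each nonadjacent row–column pair of $T$ is at odd distance at least 3. It is therefore mapped to a 1-entry with probability at most $\eta$. There are fewer than $|V(T)|^2$ such pairs, so some $\varphi$ preserves all edges and all row–column non-edges. The attached leaves force $\varphi$ to be injective on $F$. This is an induced copy of $F$, a contradiction.

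*Excluded long cycles.* Here we use [HZ, §§3.1–3.2]. For a stable class with no long induced cycles, there is a constant $\ell$ such that each connected component has a partition into bags, arranged in a rooted tree, with these properties:

- the root bag is a single vertex, and every other bag lies in the neighbourhood of one vertex;
- every edge joins a bag to one of its ancestors;
- every bag has edges to at most $\ell$ ancestors.

For each bag, take the rectangle between that bag and its neighbours in descendant bags. These rectangles are dominated and form an $(\ell+1)$-cover. ∎

**Proof of Theorem 4.** Suppose that $\mathcal M$ is stable and that $\kappa(M),\kappa(\overline M)>\eta>0$ for all $M\in\mathcal M$. A distribution on the 1-entries of a submatrix is also a distribution on the 1-entries of the whole matrix. So Theorem 8 gives a $t$-cover of every submatrix of $M$ and of $\overline M$, with $t$ constant. Now apply Lemma 6.

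Conversely, suppose $\mathsf D^{\rm EQ}(\mathcal M)\le q$. Then $\mathsf R(\mathcal M)=O(1)$, so $\mathcal M$ is stable. Let $\pi$ be a distribution on the 1-entries of some $M\in\mathcal M$. Some accepting leaf of the protocol has $\pi$-mass at least $2^{-q}$. The entries that reach it are described by at most $q$ conditions, each of the form $f_i(a)=g_i(b)$ or $f_i(a)\ne g_i(b)$.

For each condition of the second form, independently choose a uniformly random set $S_i$ of values. Keep only the rows with $f_i(a)\in S_i$ and the columns with $g_i(b)\notin S_i$. Each entry of the leaf survives with probability at least $4^{-q}$. So for some choice, the set $E$ of surviving entries of the leaf has $\pi(E)\ge\delta:=8^{-q}$.

On the kept rows and columns, $E$ is defined by equalities alone. It is therefore a union of all-one rectangles with pairwise disjoint row sets and pairwise disjoint column sets.

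Call a row or column $v$ *light* if $\pi(E\mid v)<\delta/3$. The entries of $E$ with a light endpoint have total mass at most $2\delta/3$. So with probability at least $\delta/3$, the middle edge $(v_2,v_1)$ of the three-step $\pi$-walk lies in $E$ and has no light endpoint.

Given such a middle edge, the other two edges are independent, and each lies in $E$ with probability at least $\delta/3$. If all three lie in $E$, they lie in one of its rectangles, and so $M(v_0,v_3)=1$. Thus $\kappa(M)\ge(\delta/3)^3$. The same argument applies to $\overline M$. ∎

The constants obtained from Theorem 8 are of tower type in $d(k)$. We have not tried to optimize them.
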